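\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\I}{\mathrm i}
\newcommand{\eps}{\varepsilon}

\title{Continuous Spectrum and Decay of Waves\\ on Fermi--Pasta--Ulam Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the infinite anharmonic chain
\[
 m_n\ddot q_n=g_nV'(q_{n+1}-q_n)-g_{n-1}V'(q_n-q_{n-1})
\]
at nonzero energy per particle, with arbitrary masses and couplings bounded away from zero and infinity. For $V(r)=r^{-2}$ we prove that, at every temperature and pressure, almost every ergodic component of the Gibbs state has absolutely continuous spectrum, and hence is mixing. Three aspects of this result stand out: (1) it concerns the deterministic dynamics for infinite time and uses no integrability, (2) it shows that almost periodic motions have Gibbs measure zero, (3) it holds for random masses at arbitrarily low temperature, where the harmonic approximation has pure point spectrum. For power-law potentials, which include a stabilized FPU-$\alpha$ chain, we also prove that every bounded wave, for instance a cnoidal wave, loses its coherence under arbitrarily small independent noise in the initial data. The proofs combine symmetries which reparametrize time with the finite speed of propagation. Ergodicity of the Gibbs state itself is not proved.
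\end{abstract}

\section{Introduction}

The Fermi--Pasta--Ulam (FPU) chain is the Hamiltonian system
\begin{equation}\label{fpu}
 m_n\ddot q_n=g_nV'(q_{n+1}-q_n)-g_{n-1}V'(q_n-q_{n-1}).
\end{equation}
Here $q_n$ is the position of the $n$th particle and $V$ is an anharmonic potential. In the classical model the masses $m_n$ and couplings $g_n$ equal one. Other choices give diatomic and disordered chains.

Fermi, Pasta, Ulam and Tsingou \cite{FPU} expected a weak nonlinearity to destroy the quasi-periodic motion of the harmonic chain, and observed recurrence instead. For statistical mechanics the decisive question is whether such regular motion survives when the potential and the energy per particle are fixed and the number of particles is infinite. In this paper\\
-- we show that, for inverse-square springs, almost no thermal trajectory retains any discrete frequency, however low the temperature and however strong the disorder\\
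-- we show that, for power-law springs, coherent waves far from equilibrium die out once the initial data carry any noise\\
-- and we trace both facts to one mechanism: in one dimension, a change of the initial data too small to be detected statistically can have a large effect on the local clock.

We first recall what is known and then describe the results informally.

{\bf 1. Invariant tori.} For a fixed number of particles and small energy, KAM theory provides many quasi-periodic solutions \cite{Rink}. In infinite disordered lattices, almost periodic solutions of finite total energy go back to Fr\"ohlich, Spencer and Wayne \cite{FSW}. At positive temperature one expects tori to have measure zero. Basko \cite{Basko} gives a physical argument for this in the disordered Schr\"odinger chain. The theorems available in this regime point the other way: they show that near-integrable behaviour lasts for a long time, both in FPU chains \cite{MBC,GMMP} and in disordered chains \cite{DHP}. See \cite{BCM} for a recent survey.

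{\bf 2. Coherent waves.} Friesecke and Mikikits-Leitner \cite{FM} proposed to approach the infinite chain at nonzero energy per particle through periodic and quasi-periodic waves and their long-time stability. They constructed exact travelling waves asymptotic to the cnoidal waves of the KdV equation. These oscillate forever.

{\bf 3. Ergodic theory of infinite systems.} Strong ergodic properties are known for hard rods \cite{AGL} and harmonic crystals \cite{LL}, and thermalization is known for certain periodically driven systems of algebraic origin \cite{Kap}. For harmonic chains the answer depends on the masses. With equal masses the thermal state is mixing. With independent random masses the spectrum is pure point \cite{DKS}, and in the thermal state each bond length is a countable sum of harmonic oscillations.

Two gaps remain.
\begin{itemize}
\item The results on anharmonic chains concern zero energy per particle, special solutions, or finite times.
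\item The results on typical trajectories for infinite time rely on solving the dynamics explicitly.
\end{itemize}

Our main result addresses both. Let $V(r)=r^{-2}$, and draw the initial data from a Gibbs state. Then almost surely every bounded continuous observable $f$ of the trajectory $x(t)$, with time average $\bar f$, satisfies
\begin{equation}\label{informal}
 \lim_{t\to\infty}\ \lim_{T\to\infty}\frac1T\int_0^Tf(x(u))\,f(x(u+t))\,du=\bar f^{\,2}.
\end{equation}
In fact the power spectrum of $f(x(t))-\bar f$ is absolutely continuous. Only nearest neighbours interact, so this chain is not the integrable Calogero--Moser system. At low temperature it is an arbitrarily weak anharmonic perturbation of a harmonic chain, and for equal masses and couplings it is of the type studied in \cite{FM}; see Appendix~\ref{app}. For random masses, the anharmonicity therefore removes the entire point spectrum at nonzero frequencies. We know of no earlier mixing theorem for the ergodic components of a deterministic anharmonic chain which does not use integrability.

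It matters that \eqref{informal} is a statement about single trajectories. Correlations averaged over the ensemble decay even for uncoupled anharmonic oscillators, whose motion is periodic, simply because the frequencies are random.

Our second result concerns potentials homogeneous of degree $\gamma>2$. Take any bounded initial profile and add independent noise of size $\delta$. Then the amplitude per particle of each nonzero Fourier mode of the velocity is at most
\begin{equation}
 C\,\delta^{-1}\,t^{-2/(\gamma+2)}
\end{equation}
at time $t$. In the harmonic chain these amplitudes oscillate forever, with or without noise. So in these chains the coherent oscillation of the waves of \cite{FM} does not persist under random perturbations which are arbitrarily small in $\ell^\infty$.

Several ideas in the proofs have earlier sources. Mountford \cite{Mou} and Ram\'irez and Varadhan \cite{RV} showed that limit states of one-dimensional \emph{stochastic} particle systems are stationary, because slightly speeding up the random clocks in a light cone is almost undetectable. Our second result is a deterministic counterpart, with scaling in place of the clocks. Phase fluctuations as an obstacle to collective oscillation in low dimensions are discussed in \cite{GMSB}. The conformal symmetry of inverse-square forces is classical \cite{AFF}. Deducing mixing and absolute continuity from shearing is familiar from horocycle flows \cite{Mar,FU}, although here the symmetry group does not preserve the measure. The construction of the dynamics follows \cite{LLL,MPPT}.

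We end this Introduction with the limits of the results. Both use an exact symmetry of $V$, and we do not treat general potentials. We also do not prove that the Gibbs state has only one ergodic component. Thus the results concern the loss of phase memory, and do not assert equipartition or transport of energy.

\section{Main results}

Put $r_n=q_{n+1}-q_n$, $v_n=\dot q_n$ and $x_n=(r_n,v_n)$. Then \eqref{fpu} becomes
\begin{equation}\label{eq}
 \dot r_n=v_{n+1}-v_n,\qquad m_n\dot v_n=g_nV'(r_n)-g_{n-1}V'(r_{n-1})\qquad(n\in\Z).
\end{equation}
Throughout, $(m_n)$ and $(g_n)$ are arbitrary sequences in $[\Lambda^{-1},\Lambda]$ for some $\Lambda\ge1$. The potential is one of
\begin{align}
 V(r)&=r^{-2}, && r\in J=(0,\infty),\tag{I}\\
 V(r)&=c_+\max(r,0)^\gamma+c_-\max(-r,0)^\gamma, && r\in J=\R,\tag{P}
\end{align}
where $\gamma>2$ and $c_\pm\ge0$. The phase space is $X=(J\times\R)^\Z$ with the product topology. We write $\D$ for the real functions on $X$ which depend on finitely many $x_n$ and are smooth and compactly supported in those variables.

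A solution defined for all $t\in\R$ is called \emph{tempered} if
\[
 \sup_{|t|\le T}V''(r_n(t))=o(n^2)\quad\text{as }|n|\to\infty,\quad\text{for every }T.
\]
In case (I), the Gibbs state with temperature $\vartheta>0$ and pressure $P>0$ is the product probability measure
\[
 \mu=\bigotimes_{n\in\Z}\frac1{Z_n}\exp\Big(-\frac1\vartheta\Big(\frac{m_nv_n^2}2+g_nV(r_n)+Pr_n\Big)\Big)\,dr_n\,dv_n .
\]
By Lemma~\ref{dyn} below, tempered solutions are unique. They exist for all bounded data in case (P). In case (I) they exist for $\mu$-almost all data and define a flow $\Phi_t$ preserving $\mu$. Let
\[
 \mu=\int\nu\,d\pi(\nu)
\]
be the ergodic decomposition under this flow. The \emph{spectral measure} of $f\in L^2(\nu)$ is the measure $\sigma_f$ on $\R$ with $\langle f\circ\Phi_t,f\rangle_{L^2(\nu)}=\int e^{\I\omega t}\,d\sigma_f(\omega)$.

\begin{remark}
Heuristically, a permanent oscillation is impossible for the following reason. Suppose the particles near the origin oscillate with phase $\omega t$. Add the small velocity $bq_n$ to the $n$th particle, so that the chain expands uniformly. For inverse-square springs the new solution is the old one, dilated and with time reparametrized. Its phase is $\omega t/(1+bt)\approx\omega t-\omega bt^2$. Up to time $t$ only about $t$ particles influence the origin, and the relative entropy of the change in their velocities is of order $b^2t^3$. For $t^{-2}\ll b\ll t^{-3/2}$ the new solution is thus statistically indistinguishable from a thermal one, although its phase is far from linear.
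\end{remark}

We turn this into a proof by means of a propagation estimate (Section~\ref{s3}), a change of measure (Section~\ref{s4}) and an estimate for four-point functions (Section~\ref{s5}).

\begin{theorem}\label{main}
Let $V(r)=r^{-2}$ and $\vartheta,P>0$. Then the following hold.
\begin{itemize}
\item[(a)] (spectrum and mixing) For $\pi$-almost every $\nu$, every $f\in L^2(\nu)$ with $\int f\,d\nu=0$ has an absolutely continuous spectral measure. In particular $(X,\nu,\Phi_t)$ is mixing.
\item[(b)] (absence of almost periodic motion) For $\mu$-almost every initial condition, the limits in \eqref{informal} exist and \eqref{informal} holds for every bounded continuous $f:X\to\R$, and none of the functions $r_n(\cdot)$, $v_n(\cdot)$ is almost periodic.
\item[(c)] (relaxation) If the probability measure $\mu_0$ is absolutely continuous with respect to $\mu$, then $\int f\circ\Phi_t\,d\mu_0$ converges as $t\to\infty$ for every bounded measurable $f$.
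\end{itemize}
\end{theorem}

For the second result, fix a probability density $\varrho\in C_c^\infty(\R^2)$ with
\begin{equation}\label{fisher}
 \int_{\{\varrho>0\}}\frac{|\partial^\alpha\varrho|^2}{\varrho}<\infty\quad\text{for every multi-index }\alpha .
\end{equation}
A multiple of $\exp(-1/(1-|z|^2))$ on the unit disc is an example. Let $\zeta_n$ be independent with density $\varrho$.

\begin{theorem}\label{waves}
Let $V$ be of the form (P) and put $\lambda=2/(\gamma+2)$. Let $x(t)$ be the tempered solution with $x_n(0)=x_n^*+\delta\zeta_n$, where $(x_n^*)$ is any bounded sequence and $0<\delta\le1$. The following hold for $t\ge1$, with constants independent of $t$, $\delta$ and $k$.
\begin{itemize}
\item[(a)] (decay of oscillations) For $f\in\D$ and $j\ge1$,
\[
 \Big|\frac{d^j}{dt^j}\,\E f(x(t))\Big|\le C_{f,j}\,(\delta t^\lambda)^{-j}.
\]
\item[(b)] (decay of Fourier modes) If $c_\pm>0$, then for each $t$ and each $k\notin2\pi\Z$, almost surely,
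\[
 \limsup_{N\to\infty}\Big(\Big|\frac1N\sum_{n=1}^Ne^{-\I kn}v_n(t)\Big|+\Big|\frac1N\sum_{n=1}^Ne^{-\I kn}\dot v_n(t)\Big|\Big)\le\frac{C}{\delta t^\lambda|\sin(k/2)|}.
\]
\item[(c)] (stationarity of limits) Suppose $c_\pm>0$, $m_n=g_n=1$, and $x^*$ is periodic. Then the laws of $x(t)$ are tight. Each weak limit point $\nu$ as $t\to\infty$ satisfies $\int\mathcal Af\,d\nu=0$ for all $f\in\D$, where $\mathcal A$ is the vector field \eqref{eq}.
\end{itemize}
\end{theorem}

Below, constants $C$ may depend on $\Lambda,V,\vartheta,P,\varrho$, on a bound for $x^*$, on the observable, and on the order of a derivative or moment. They do not depend on $\delta$ or on any length or time scale.

\section{Propagation and the infinite-volume limit}\label{s3}

\begin{lemma}[Propagation estimate]\label{prop}
Let $K,T\ge1$ and let $L\ge16\Lambda KT$ be an integer. Suppose $x$ and $\tilde x$ satisfy, for $|t|\le T$, those equations of \eqref{eq} which involve only sites $|n|\le L$. Suppose that for $|n|\le L$ they have the same initial data, and $V''(r_n),V''(\tilde r_n)\le K^2$ on $[-T,T]$. Then
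\[
 |x_n(t)-\tilde x_n(t)|\le Ce^{-L/2}\qquad(|n|\le L/2-1,\ |t|\le T).
\]
\end{lemma}

\begin{proof}
It suffices to treat $t\ge0$. Put $F_n=g_nV'(r_n)$ and $d_j=\max_{|n|\le j}|F_n-\tilde F_n|$. In both cases (I) and (P), the maximum of $V''$ on a compact interval is attained at an endpoint, so $|F_n-\tilde F_n|\le\Lambda K^2|r_n-\tilde r_n|$. Also $|V'|$ is bounded by a constant times a power of $V''$, so $d_L\le CL^c$ for some $c$. For $|n|<L$,
\[
 \ddot r_n=\frac{F_{n+1}-F_n}{m_{n+1}}-\frac{F_n-F_{n-1}}{m_n}.
\]
Hence $d_j(t)\le4\Lambda^2K^2\int_0^t(t-u)\,d_{j+1}(u)\,du$ for $j<L$. Take $j=\lfloor L/2\rfloor$ and iterate $l=L-j$ times. Since $l\ge L/2\ge e^2\Lambda KT$,
\[
 d_j(t)\le CL^c\,\frac{(2\Lambda KT)^{2l}}{(2l)!}\le CL^c\Big(\frac{e\Lambda KT}{l}\Big)^{2l}\le CL^ce^{-L}.
\]
Integrating the equations for $\ddot r_n$ and $\dot v_n$, and using $T\le L$, gives the claim.
\end{proof}

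Let $x^N(t)$ be the solution of \eqref{eq} on the ring formed by the sites $|n|\le N$, with initial data $x_n(0)$. It exists for all time, because the energy $\sum_{|n|\le N}(m_nv_n^2/2+g_nV(r_n))$ is conserved.

\begin{lemma}[Infinite dynamics]\label{dyn}
(a) A tempered solution is determined by its initial value.

(b) In case (P), bounded data have a tempered solution. For $T\ge1$ there is $N_0(T)\le CT^{2\gamma/(\gamma+2)}$ such that
\begin{equation}\label{ring}
 |x_n(t)-x_n^N(t)|\le Ce^{-N/2}\qquad(N\ge N_0(T),\ |n|\le N/2-1,\ |t|\le T).
\end{equation}

(c) In case (I), tempered solutions define a Borel flow $\Phi_t$ on a set of full $\mu$-measure, and this flow preserves $\mu$. For all $p,K,L,T\ge1$,
\begin{equation}\label{tail}
 \mu\Big(\max_{|n|\le L,\ |t|\le T}V''(r_n(t))>K^2\Big)\le C_p\,LT\,K^{-p}.
\end{equation}
\end{lemma}

\begin{proof}
(a) Apply Lemma~\ref{prop} with $K=o(L)$ and let $L\to\infty$.

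(b) The energy of $x^N$ is at most $CN$, so $V''(r_n^N)\le CN^{1-2/\gamma}$ at all times. Lemma~\ref{prop} therefore applies to $x^N$ and $x^{N+1}$ with $L=N$ as soon as $N^{1/2+1/\gamma}\ge CT$. Summing over $N$ gives a limit which solves \eqref{eq} and satisfies \eqref{ring}. Taking $N=2|n|+2$ shows that it is tempered.

(c) The ring dynamics preserves Lebesgue measure, the energy and $\sum r_n$. So it preserves the marginal of $\mu$ on the sites $|n|\le N$. All moments of $r_n^{-1}$ and $v_n$ are bounded uniformly in $n$, and therefore
\begin{equation}\label{mom}
 \E\sup_{|t|\le T}r_n^N(t)^{-p}\le\E\, r_n(0)^{-p}+p\int_{-T}^T\E\big[(r_n^N)^{-p-1}|\dot r_n^N|\big]\,dt\le C_pT .
\end{equation}
This gives \eqref{tail} for $x^N$ when $L\le N$. By the Borel--Cantelli lemma, almost surely $V''(r_n^N)\le N$ on $[-T,T]$ for all $|n|\le N$ and all large $N$. By Lemma~\ref{prop}, each $x_n^N$ then converges, locally uniformly in $t$. By Fatou's lemma the bound \eqref{mom} passes to the limit. So the limit has $r_n(t)>0$, solves \eqref{eq} and satisfies \eqref{tail}. It is tempered by Borel--Cantelli, and its law at each time is $\mu$.

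The tempered solutions form a shift-invariant Borel subset of the Polish space $C(\R,X)$. By (a), evaluation at $t=0$ is injective on this subset, hence a Borel isomorphism onto its image. It carries the time shift to the flow $\Phi_t$.
\end{proof}

\section{Uniformly expanding solutions}\label{s4}

In this section and the next, $V(r)=r^{-2}$ and $\E$ is expectation with respect to $\mu$. Given a solution $x$, we recover positions by $q_0(t)=\int_0^tv_0$ and $q_{n+1}=q_n+r_n$. For $b\in\R$ and $1+bu>0$ put
\[
 q_n^b(u)=(1+bu)\,q_n(\tau),\qquad \tau=\frac u{1+bu}.
\]
Then
\[
 \dot q_n^b(u)=bq_n(\tau)+\frac{v_n(\tau)}{1+bu},\qquad \ddot q_n^b(u)=\frac{\dot v_n(\tau)}{(1+bu)^3}.
\]
Since $V'$ is homogeneous of degree $-3$, the corresponding $x^b$ again solves \eqref{eq}. Its initial data are $(r_n(0),\,v_n(0)+bq_n(0))$. In terms of the inverse time change $\varphi_b(\tau)=\tau/(1-b\tau)$,
\begin{equation}\label{conf}
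 x_n^b(\varphi_b(\tau))=\Big(\frac{r_n(\tau)}{1-b\tau},\ (1-b\tau)v_n(\tau)+bq_n(\tau)\Big).
\end{equation}

We now show that thermal correlations change only slowly when their time arguments are moved by $\varphi_b$. Fix $f\in\D$. Let $T$ be large, and put
\begin{equation}\label{scales}
 R=T^{3/5},\quad S=T^{9/5},\quad\eps=T^{-1/20},\quad D=[T/4,4T]\times[R/4,2S].
\end{equation}
For $(t,s)\in D$ let $(\tau_1,\dots,\tau_4)=(0,t,s,t+s)$ and
\[
 H_{t,s}(b)=\E\prod_{i=1}^4f\big(x(\varphi_b(\tau_i))\big),\qquad|b|\le\frac{100}{ts}.
\]

\begin{lemma}[Approximate conformal invariance]\label{inv}
For large $T$ and each $(t,s)\in D$ there is a smooth function $\tilde H_{t,s}$ on the interval $|b|\le100/(ts)$ such that
\[
 |H_{t,s}-\tilde H_{t,s}|\le CT^{-2},\qquad|\tilde H_{t,s}^{(j)}|\le C_j(\eps ts)^j\quad(j\ge0).
\]
\end{lemma}

\begin{proof}
Put $M=\max(T,s)$ and $L=\lceil MT^{1/30}\rceil$. Considering $s\le T$ and $s\ge T$ separately, we find $M^{3/2}\le CT^{9/10}s$. Thus
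\begin{equation}\label{L}
 L^{3/2}\le C\eps ts,\qquad |b|M\le C/R .
\end{equation}
In particular the times $u_i=\varphi_b(\tau_i)$ lie in $[0,6M]$ for large $T$.

\emph{Step 1: change of measure.} In this step $r_n,v_n,q_n$ denote values at time $0$, so the $q_n$ are functions of $(r_n)$. Let $\Psi_b$ replace $v_n$ by $v_n+bq_n$ for $|n|\le L$ and leave all other coordinates unchanged. The velocities are Gaussian and independent of $(r_n)$. So for bounded measurable $F$,
\begin{equation}\label{CM}
 \E F=\E[w_b\,F\circ\Psi_b],\qquad
 w_b=\exp\Big(-\frac1\vartheta\sum_{|n|\le L}m_n\big(bq_nv_n+\tfrac12b^2q_n^2\big)\Big).
\end{equation}
Let $A$ be the event $\sum_{|n|\le L}r_n\le C_0L$, which is invariant under $\Psi_b$. The $r_n$ are independent with a uniformly bounded exponential moment, so $\mu(A^c)\le e^{-L}$ if $C_0$ is large.

Write $w_b=\exp(-b\varsigma Y-b^2\varsigma^2/2)$, where $\varsigma^2=\vartheta^{-1}\sum_{|n|\le L}m_nq_n^2$ and $Y$ is a standard Gaussian given $(r_n)$. On $A$ we have $\varsigma\le CL^{3/2}$, so $|b|\varsigma\le1$ for large $T$ by \eqref{L}. The derivative $\partial_b^jw_b$ equals $\varsigma^jw_b$ times a fixed polynomial in $Y+b\varsigma$. Hence
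\begin{equation}\label{w}
 \|1_A\,\partial_b^jw_b\|_{L^2(\mu)}\le C_jL^{3j/2}\qquad(j\ge0).
\end{equation}
Let $y$ be the tempered solution with $y(0)=\Psi_bx(0)$. It exists almost surely by \eqref{CM}, and
\begin{equation}\label{Hy}
 H_{t,s}(b)=\E\Big[1_Aw_b\prod_if(y(u_i))\Big]+O(e^{-L}).
\end{equation}

\emph{Step 2: comparison with the expanding solution.} Let $B$ be the set of initial data whose solution has $V''(r_n(u))>T^{1/20}$ for some $|n|\le L$ and $|u|\le12M$. By \eqref{tail} with large $p$, $\mu(B)\le CT^{-4}$. By \eqref{CM}, the event $y(0)\in B$ contributes at most $C\mu(B)$ to \eqref{Hy}. By \eqref{w}, the event $x(0)\in B$ has mass at most $C\mu(B)^{1/2}$ under $1_Aw_b\,d\mu$.

Outside these two events, $y$ and $x^b$ solve \eqref{eq} for $|u|\le6M$ and have the same initial data on $|n|\le L$. Since $1+bu\ge1/2$, both satisfy $V''(r_n(u))\le16T^{1/20}$ for these $n$ and $u$. For large $T$ we have $L\ge16\Lambda\cdot4T^{1/40}\cdot6M$. So Lemma~\ref{prop} gives $|f(y(u_i))-f(x^b(u_i))|\le Ce^{-L/2}$. As $f$ is bounded, the function
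\[
 \tilde H_{t,s}(b)=\E\Big[1_Aw_b\prod_if\big(x^b(\varphi_b(\tau_i))\big)\Big]
\]
differs from $H_{t,s}(b)$ by at most $CT^{-2}$.

\emph{Step 3: derivatives.} By \eqref{conf}, the last integrand depends on $b$ explicitly, and involves $x$ only at fixed times. No derivative of the flow is needed. The $j$th derivative of $f(x^b(\varphi_b(\tau_i)))$ in $b$ is at most $C_j(M\Xi_i)^j$ in absolute value, where
\[
 \Xi_i=1+\sum_n\big(r_n(\tau_i)+|v_n(\tau_i)|+M^{-1}|q_n(\tau_i)|\big)
\]
and the sum runs over the sites on which $f$ depends. All moments of $\Xi_i$ are bounded, by stationarity and the identity $q_n(\tau)=q_n(0)+\int_0^\tau v_n$. Since $M\le L^{3/2}$, the Leibniz rule, \eqref{w} and Cauchy--Schwarz give $|\tilde H_{t,s}^{(j)}|\le C_jL^{3j/2}$. Now use \eqref{L}.
\end{proof}

\section{Spectrum of the ergodic components}\label{s5}

This section proves Theorem~\ref{main}. We combine
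\begin{itemize}
\item[(i)] the approximate conformal invariance of Lemma~\ref{inv},
\item[(ii)] a change of variables which converts it into a bound on the dependence of a four-point function on its last time argument, and
\item[(iii)] an averaging inequality of van der Corput type, which bounds correlations in the ergodic components by four-point functions of $\mu$.
\end{itemize}
We keep the notation \eqref{scales} and put $D'=[T/3,3T]\times[R/2,S]$.

\subsection{A change of variables}

The times $(0,t,s,t+s)$ satisfy $\tau_1+\tau_4=\tau_2+\tau_3$. The map $\varphi_b$ breaks this relation by an amount $h\approx2bts$. We use $h$ as the parameter.

\begin{lemma}\label{change}
For large $T$ there are smooth functions $t_h,s_h,b_h$ of $(t,s)\in D$ and $|h|\le48$ with the following properties.
\begin{itemize}
\item[(a)] $\varphi_{b_h}$ maps $(0,t,s,t+s)$ to $(0,t_h,s_h,t_h+s_h+h)$.
\item[(b)] The map $(t,s)\mapsto(t_h,s_h)$ is a diffeomorphism of $D$ onto a set containing $D'$. Its Jacobian $J_h$ is positive and bounded by $C$.
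\item[(c)] $|b_h|\le100/(ts)$, and for $j\ge1$,
\[
 |\partial_h^j\log t_h|+|\partial_h^j\log s_h|+|\partial_h^jJ_h|\le C_jR^{-j},\qquad|\partial_h^jb_h|\le\frac{C_jR^{1-j}}{ts}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Starting from $(t,s,0)$ at $h=0$, solve
\[
 \partial_ht_h=\frac{t_h^2}Q,\quad\partial_hs_h=\frac{s_h^2}Q,\quad\partial_hb_h=\frac1Q,\qquad Q=2t_hs_h+2h(t_h+s_h)+h^2 .
\]
Each of $u=t_h$, $u=s_h$ and $u=t_h+s_h+h$ satisfies $\partial_hu=u^2/Q$. So $1/u+b_h$ is constant, which is (a).

For existence and the estimates, use the variables $\xi=\log(t_h/R)$, $\eta=\log(s_h/R)$ and $z=h/R$. The equations become
\[
 \partial_z\xi=\frac{e^{-\eta}}{\hat Q},\quad\partial_z\eta=\frac{e^{-\xi}}{\hat Q},\qquad\hat Q=2+2z(e^{-\xi}+e^{-\eta})+z^2e^{-\xi-\eta}.
\]
This vector field does not depend on $T$. On the region $\xi,\eta\ge-2$, $|z|\le1/100$ we have $\hat Q\ge1$, and the field is bounded together with all its derivatives. Initially $\xi,\eta\ge-\log4>-2$. So for large $T$ the flow exists for $|z|\le48/R$, and all its derivatives in $z$ and in the initial point are bounded. It moves points by $O(1/R)$, forwards and backwards. In particular, points of $D'$ flow back into $D$.

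Let $\xi_0,\eta_0$ be the initial values. Then
\[
 J_h=e^{\xi-\xi_0+\eta-\eta_0}\det\frac{\partial(\xi,\eta)}{\partial(\xi_0,\eta_0)},\qquad ts\,\partial_hb_h=\frac{e^{\xi_0-\xi+\eta_0-\eta}}{\hat Q}\le2 .
\]
Both expressions have bounded $z$-derivatives of all orders. Since $\partial_h=R^{-1}\partial_z$, this gives (b) and (c).
\end{proof}

\subsection{The four-point estimate}

Define
\[
 G(t,s,h)=\E\big[f(x(0))\,f(x(t))\,f(x(s))\,f(x(t+s+h))\big],
\]
and let $\Delta_aF(h)=F(h+a)-F(h)$.

\begin{lemma}\label{four}
Let $\rho$ be smooth and supported in $D'$, with $|(t\partial_t)^i(s\partial_s)^j\rho|\le C_{ij}$ for all $i,j\ge0$. Put
\[
 \Gamma(h)=\iint\rho(t,s)\,G(t,s,h)\,dt\,ds .
\]
Then for large $T$, $0<a\le2$ and $-24a\le h_0\le0$,
\[
 |\Delta_a^{24}\Gamma(h_0)|\le C\,S\,T^{-1/5}.
\]
\end{lemma}

\begin{proof}
Only values $|h|\le48$ occur. By Lemma~\ref{change}(a) and (b),
\[
 \Gamma(h)=\iint_D\rho(t_h,s_h)\,J_h\,H_{t,s}(b_h)\,dt\,ds .
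\]
Fix $(t,s)\in D$. Replacing $H_{t,s}$ by $\tilde H_{t,s}$ changes the integrand by $O(T^{-2})$. By the chain rule and Lemmas~\ref{inv} and~\ref{change}(c), for $j\ge1$,
\[
 |\partial_h^j\tilde H_{t,s}(b_h)|\le C\sum_{i=1}^j(\eps ts)^i\,\frac{R^{i-j}}{(ts)^i}\le C\eps^j,\qquad
 |\partial_h^j(\rho(t_h,s_h)J_h)|\le CR^{-j}\le C\eps^j .
\]
So the modified integrand has $24$th derivative $O(\eps^{24})=O(T^{-6/5})$. The $24$th difference of the original integrand is therefore $O(T^{-6/5})$. The area of $D$ is $O(TS)$.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{main}]
(a) Fix $f\in\D$ and $a\in\{1,\sqrt2\}$, and put $c_\nu(t)=\int f\cdot f\circ\Phi_t\,d\nu$. We claim that for large $T$,
\begin{equation}\label{key}
 \int\!\!\int_T^{2T}|\Delta_a^{24}c_\nu(t)|^2\,dt\,d\pi(\nu)\le CT^{-1/5}.
\end{equation}
Let $\beta_i=(-1)^i\binom{24}{i}$ and
\[
 U_t=\sum_{i=0}^{24}\beta_i\,f\cdot f\circ\Phi_{t+ia},\qquad\text{so that}\qquad\Delta_a^{24}c_\nu(t)=\int U_t\,d\nu .
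\]
Take a smooth probability density $\kappa_0$ supported in $[0,1]$. The function $\kappa(u)=\int\kappa_0(u+u')\kappa_0(u')\,du'$ is smooth, even and supported in $[-1,1]$. Since $\nu$ is invariant, $U_t$ and $\int\kappa_0(u)\,U_t\circ\Phi_{Su}\,du$ have the same $\nu$-mean. Apply Cauchy--Schwarz to the latter and integrate over $\nu$. This gives
\begin{equation}\label{vdc}
 \int|\Delta_a^{24}c_\nu(t)|^2\,d\pi(\nu)\le\frac2S\int_0^\infty\kappa(s/S)\,\E[U_t\cdot U_t\circ\Phi_s]\,ds,
\end{equation}
where
\[
 \E[U_t\cdot U_t\circ\Phi_s]=\sum_{i,j=0}^{24}\beta_i\beta_j\,G\big(t+ia,\,s,\,(j-i)a\big).
\]
Choose a smooth $\psi\ge0$ supported in $[1/2,5/2]$ and equal to $1$ on $[1,2]$. Choose a smooth $\chi$ equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,\infty)$. Multiply \eqref{vdc} by $\psi(t/T)$ and integrate in $t$. As $U_t$ is bounded, inserting the factor $\chi(s/R)$ changes the right-hand side by at most $CTR/S=CT^{-1/5}$.

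Let $\Gamma_i$ be the function of Lemma~\ref{four} for the weight
\[
 \rho_i(t,s)=\psi\big((t-ia)/T\big)\,\chi(s/R)\,\kappa(s/S),
\]
which satisfies the hypotheses of that lemma uniformly in $T$. What remains of the right-hand side is
\[
 \frac2S\sum_{i,j}\beta_i\beta_j\,\Gamma_i((j-i)a)=\frac2S\sum_i\beta_i\,\Delta_a^{24}\Gamma_i(-ia)=O(T^{-1/5}).
\]
This proves \eqref{key}.

Sum \eqref{key} over dyadic $T$. Since $c_\nu$ is bounded and even, we get $\Delta_a^{24}c_\nu\in L^2(\R)$ for $\pi$-almost every $\nu$. This function is the Fourier transform of the measure $(e^{\I a\omega}-1)^{24}\,d\sigma_f(\omega)$, which is therefore absolutely continuous by Plancherel's theorem. The multipliers for $a=1$ and $a=\sqrt2$ vanish simultaneously only at $\omega=0$. So $\sigma_f$ is absolutely continuous on $\R\setminus\{0\}$. By ergodicity of $\nu$, its atom at $0$ is $(\int f\,d\nu)^2$. Hence $f-\int f\,d\nu$ has an absolutely continuous spectral measure.

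For each $N$ choose a countable, uniformly dense set of smooth compactly supported functions of $(x_n)_{|n|\le N}$. The union of these sets spans a dense subspace of $L^2(\nu)$ for every probability measure $\nu$ on $X$. For $\pi$-almost every $\nu$ the conclusion above holds for all of its members. The vectors with absolutely continuous spectral measure form a closed subspace, so this subspace contains every function of mean zero. Mixing follows from the Riemann--Lebesgue lemma.

(b) Apply Birkhoff's theorem to a countable convergence-determining family of functions on $C(\R,X)$. For $\mu$-almost every initial condition, the empirical measures $T^{-1}\int_0^T\delta_{x(u+\cdot)}\,du$ converge weakly to the law of the trajectory under the ergodic component $\nu$ of that initial condition. So for every bounded continuous $f$ we have $\bar f=\int f\,d\nu$, and the inner limit in \eqref{informal} is $c_\nu(t)=\int f\cdot f\circ\Phi_t\,d\nu$. Mixing gives \eqref{informal}.

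If $f(x(\cdot))$ is almost periodic, then so is $c_\nu$. Having a limit, $c_\nu$ must be constant. Then $(f(x(\cdot))-\bar f)^2$ is almost periodic with mean zero, so $f(x(\cdot))$ is constant. Apply this to $f=\arctan r_n$ and $f=\arctan v_n$. The events $\dot r_n(0)=0$ and $\dot v_n(0)=0$ are $\mu$-null, which proves (b).

(c) Let $F=d\mu_0/d\mu$. For $\pi$-almost every $\nu$ we have $F\in L^1(\nu)$, and mixing gives $\int F\cdot f\circ\Phi_t\,d\nu\to\int F\,d\nu\int f\,d\nu$. These integrals are bounded by $\|f\|_\infty\int F\,d\nu$. Integrate in $\nu$ and use dominated convergence.
\end{proof}

\section{Decay of coherent waves}

In case (P) the conformal symmetry is absent, but a scaling symmetry remains. Put $d=2/(\gamma-2)$ and let $D_\sigma(r,v)=(e^{d\sigma}r,\,e^{(d+1)\sigma}v)$ act on every site. Since $d+2=(\gamma-1)d$, the function $D_\sigma x(e^\sigma t)$ is a solution whenever $x(t)$ is. So the ring flow $\Phi_t^N$ satisfies
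\begin{equation}\label{scal}
 \Phi^N_{e^\sigma t}=D_{-\sigma}\circ\Phi_t^N\circ D_\sigma .
\end{equation}
Let $\varrho_{n,\sigma}$ be the density of $D_\sigma x_n(0)$. Define the random variables
\[
 W_{j,N}=\frac{\partial_\sigma^j\big|_{\sigma=0}\prod_{|n|\le N}\varrho_{n,\sigma}(x_n(0))}{\prod_{|n|\le N}\varrho_{n,0}(x_n(0))}.
\]
All derivatives of a smooth function vanish almost everywhere on its zero set. So nothing is lost by restricting integrals to the set where the denominator is positive.

\begin{lemma}\label{score}
We have $\|W_{j,N}\|_{L^2}\le C_j(\sqrt N/\delta)^j$. The conditional expectation of $W_{j,N+1}$ given $(\zeta_n)_{|n|\le N}$ is $W_{j,N}$.
\end{lemma}

\begin{proof}
Put $w_{n,i}=(\partial_\sigma^i\varrho_{n,\sigma}|_{\sigma=0}/\varrho_{n,0})(x_n(0))$. The numerator is a combination of derivatives of $\varrho_{n,0}$ of order at most $i$, with coefficients bounded on its support. So $\|w_{n,i}\|_{L^2}\le C_i\delta^{-i}$ by \eqref{fisher}. Also $\E w_{n,i}=0$ for $i\ge1$, because $\int\varrho_{n,\sigma}=1$. By the Leibniz rule,
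\[
 W_{j,N}=\sum_{|\alpha|=j}\frac{j!}{\alpha!}\prod_{|n|\le N}w_{n,\alpha_n}.
\]
This gives the second claim. By independence, terms whose multi-indices have different supports are orthogonal. There are at most $C_jN^j$ supports, each carrying at most $C_j$ terms of norm at most $C_j\delta^{-j}$. This gives the first claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{waves}]
(a) Let $f$ be an element of $\D$ or one of the coordinates $r_0,v_0$. In each case $f_i=\partial_\sigma^i(f\circ D_{-\sigma})|_{\sigma=0}$ is a Lipschitz function of finitely many sites. Put $e_N(t)=\E f(x^N(t))$. By \eqref{scal},
\[
 e_N(e^\sigma t)=\int(f\circ D_{-\sigma})(\Phi_t^Nz)\prod_{|n|\le N}\varrho_{n,\sigma}(z_n)\,dz .
\]
The right-hand side is smooth in $\sigma$, and differentiating it does not involve derivatives of the flow. We obtain
\begin{equation}\label{ward}
 (t\partial_t)^je_N(t)=\sum_{i=0}^j\binom ji\,\E\big[f_{j-i}(x^N(t))\,W_{i,N}\big].
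\end{equation}
By Lemma~\ref{score} we may replace $W_{i,N}$ by $W_{i,N+1}$ here. Enlarge $N_0(t)$ by a constant so that $f$ depends only on sites $|n|\le N_0(t)/2-1$. Then \eqref{ring} gives
\[
 |(t\partial_t)^j(e_{N+1}-e_N)(t)|\le Ce^{-N/2}(\sqrt N/\delta)^j\qquad(N\ge N_0(t)).
\]
So $e_N(t)\to\E f(x(t))$ locally uniformly with all derivatives. Sum these bounds, and estimate \eqref{ward} at $N=N_0(t)$ by Cauchy--Schwarz. The operator $t^j\partial_t^j$ is a linear combination of the $(t\partial_t)^i$ with $i\le j$, and $\sqrt{N_0(t)}\le Ct^{1-\lambda}$. Hence
\begin{equation}\label{dec}
 \Big|\frac{d^j}{dt^j}\E f(x(t))\Big|\le C(\delta t^\lambda)^{-j}\Big(1+\max_{i\le j}\|f_i(x(t))\|_{L^2}\Big).
\end{equation}
For $f\in\D$ the $f_i$ are bounded, which proves (a).

(b) By uniqueness, the rings may be centred at any site. So \eqref{ring} and \eqref{dec} hold around each site with the same constants. Since $c_\pm>0$, comparison with $x^{2N+2}$ and conservation of its energy give
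\begin{equation}\label{energy}
 \sum_{|n|\le N}\big(v_n(t)^2+|r_n(t)|^\gamma\big)\le CN\qquad(N\ge N_0(t)).
\end{equation}
Apply \eqref{dec} with $j=1$ to $r_n$ and $v_n$. Together with \eqref{energy} this gives, for large $N$,
\[
 \frac1N\sum_{n=1}^N\Big(|\E v_{n+1}(t)-\E v_n(t)|+|\E\dot v_n(t)|\Big)\le\frac C{\delta t^\lambda}.
\]
For fixed $t$, the variables $v_n(t)$ and $\dot v_n(t)$ are bounded uniformly in $n$, by \eqref{ring}. Summation by parts gives
\[
 (e^{\I k}-1)\sum_{n=1}^Ne^{-\I kn}\,\E v_n=\sum_{n=1}^Ne^{-\I kn}(\E v_{n+1}-\E v_n)+O_t(1).
\]
This proves the bound in (b) with $v_n,\dot v_n$ replaced by their expectations.

By \eqref{ring}, $v_n(t)$ and $\dot v_n(t)$ lie within $C_te^{-l/2}$ of functions of $(\zeta_i)_{|i-n|\le l}$. So their covariances decay exponentially in space, and the averages in (b) have variance $O_t(1/N)$. By Borel--Cantelli, their differences from their expectations tend to zero almost surely along square values of $N$. Since the summands are bounded, the same holds along all $N$.

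(c) The law of $x(t)$ is invariant under translation by the period of $x^*$. So \eqref{energy} gives $\E(v_n(t)^2+|r_n(t)|^\gamma)\le C$ for all $n$ and $t$, and tightness follows. For $f\in\D$ the function $\mathcal Af$ is continuous, and $\E|\mathcal Af(x(t))|^{\gamma/(\gamma-1)}\le C$. Along a weakly convergent sequence of laws we therefore have
\[
 \int\mathcal Af\,d\nu=\lim\E\,\mathcal Af(x(t))=\lim\frac d{dt}\E f(x(t))=0,
\]
by (a).
\end{proof}

\appendix
\section{Relation to the standard FPU potentials}\label{app}

Here $g_n=1$, so that adding an affine function to $V$ does not change \eqref{fpu}.

{\bf Case (I).} Let $r_*=(2/P)^{1/3}$ and replace $q_n$ by $nr_*-q_n$. The bond variable becomes $\phi=r_*-r$, and the potential becomes
\[
 V(r_*-\phi)-V(r_*)-P\phi=\frac{3\phi^2}{r_*^4}+\frac{4\phi^3}{r_*^5}+O(\phi^4).
\]
Near $\phi=0$ this satisfies the hypotheses of \cite{FM}, so for equal masses the chain carries cnoidal waves. If $\phi$ and $v$ are measured in units of their thermal size $\sqrt\vartheta$, the cubic coefficient is $O(\sqrt\vartheta)$. In this sense Theorem~\ref{main} covers arbitrarily weak anharmonicity.

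{\bf Case (P).} For $\alpha>0$ and $r=\phi+1/(2\alpha)$, the FPU-$\alpha$ potential $\phi^2/2+\alpha\phi^3/3$ equals $\alpha r^3/3$ up to an affine function. It is unbounded below. The potential $\alpha|r|^3/3$ agrees with it on the whole region $r>0$ where the stiffness is positive, and Theorem~\ref{waves} applies to it with $\lambda=2/5$. Similarly, if $3\beta=\alpha^2$, then $\phi^2/2+\alpha\phi^3/3+\beta\phi^4/4$ equals $\beta(\phi+1/\alpha)^4/4$ up to an affine function. This chain needs no modification and has $\lambda=1/3$.

\end{document}
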